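\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, hyperref}

\title{On Frobenius structures for Toda eigenfunctions and flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\tS}{\widetilde{S}}
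\newcommand{\End}{\operatorname{End}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that, at every odd prime, the quantum connection of every flag variety has an overconvergent Frobenius structure whose constant term is the $p$-adic Gamma class. This proves a conjecture of Bai, Pomerleano and Seidel for these varieties, and extends Dwork's theorem on the Bessel function to Toda eigenfunctions of all types. We deduce the conjecture for Fano complete intersections of ample divisors in flag varieties, in dimension at least three. For Calabi--Yau complete intersection threefolds and almost all $p$, we obtain a Frobenius structure with the constant $\zeta_p(3)$ predicted by Candelas, de la Ossa and van Straten.
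\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\gf$ is a simple Lie algebra of rank $n$. We write $\hf$ for a Cartan subalgebra, $W$ for the Weyl group, $\Phi_+$ for the positive roots, $\alpha_1,\ldots,\alpha_n$ for the simple roots and $\omega_1^\vee,\ldots,\omega_n^\vee$ for the fundamental coweights. We fix an invariant form on $\hf^*$ and put $d_i=(\alpha_i,\alpha_i)/2$. For $\alpha=\sum m_i\alpha_i$ with $m_i\in\NN$, let $|\alpha|=\sum m_i$ and $\alpha!=\prod m_i!$.

The coefficients $K_\alpha(a)$ of the Toda eigenfunction with spectral parameter $a\in\hf^*$ are determined by $K_0=1$ and
\begin{equation}\label{eq:toda}
\Big(\frac{(\alpha,\alpha)}{2}+(a,\alpha)\Big)K_\alpha(a)=\sum_{i:\,m_i>0} d_i\,K_{\alpha-\alpha_i}(a).
\end{equation}
Labelle \cite{Lab} studied a $q$-analog of the numbers $K_\alpha=K_\alpha(0)$. He proved that $\alpha!^2K_\alpha$ is always an integer, which the recursion does not explain, and he found the Ap\'ery numbers among these integers in type $A_3$. In type $A_1$ we have $K_{m\alpha_1}=1/m!^2$, and the eigenfunction is the Bessel function. Dwork \cite{Dw} showed that the arithmetic of this function is governed by a Frobenius structure on its differential equation. The purpose of this paper is to construct such a structure in all types, and to compute it.

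The natural setting is quantum cohomology. Choose a nonempty set of simple roots, numbered $\alpha_1,\ldots,\alpha_\ell$. Let $\Phi_P$ be the set of positive roots that involve at least one of them, and let $N=\#\Phi_P$. Let $Y=G^\vee/P^\vee$ be the corresponding flag variety of the Langlands dual group. It has dimension $N$, and every flag variety of a simple group arises in this way. Let $D_1,\ldots,D_\ell$ be the generators of its nef cone and $x_1,\ldots,x_\ell$ the dual Novikov variables. We write $\star$ for the small quantum product and $\theta_i=x_i\,\partial/\partial x_i$. The quantum connection $\theta_i+D_i\star$ has a unique fundamental solution $S=\sum_{\beta\in\NN^\ell}S_\beta x^\beta$, with $S_\beta\in \End H^*(Y)$, such that
\begin{equation}\label{eq:S}
S\circ(\theta_i+D_i\star)=(\theta_i+D_i)\circ S,\qquad S_0=1.
\end{equation}

Now fix an odd prime $p$. Let $\KK$ be a finite extension of $\QQ_p$ containing $\sqrt p$ and an element $\pi$ with $\pi^{p-1}=-p$, and normalize $|p|=1/p$. Morita's function $\Gamma_p$ is given on $p\ZZ_p$ by a power series, with $\Gamma_p(0)=1$ and $\Gamma_p(c)\Gamma_p(-c)=1$. The \emph{$p$-adic Gamma class} $\Gamma_p(Y)$ is the product of its values at the Chern roots of $TY$.

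\begin{definition}\label{def:F}
Let $S^\pi$ be the result of substituting $x^\beta\mapsto\pi^{c_1(Y)\cdot\beta}x^\beta$ in $S$. Let $\sigma$ be the operator that sends $x^\beta v$ to $p^{-j/2}x^{p\beta}v$ for $v\in H^j(Y)$. Define
\[ \cF_Y=(S^\pi)^{-1}\circ\Gamma_p(Y)\circ\sigma\circ S^\pi.\]
We identify $\cF_Y$ with its matrix in a basis of $H^*(Y)$, whose entries lie in $\KK[\![x]\!]$. A series $\sum c_\beta x^\beta$ is \emph{overconvergent} if $|c_\beta|\le C\kappa^{\|\beta\|}$ for some $C$ and some $\kappa<1$, where $\|\beta\|=\sum|\beta_i|$.
\end{definition}

By construction, $\cF_Y$ is the horizontal map from the Frobenius pullback of the rescaled quantum connection to the connection itself whose constant term is $\Gamma_p(Y)p^{-\deg/2}$. The same definition applies to other Fano varieties. Bai, Pomerleano and Seidel \cite{BPS} conjectured that the resulting series is always overconvergent.\footnote{They work with any closed monotone symplectic manifold, on the anticanonical line $x^\beta=t^{c_1\cdot\beta}$. Our statements in several variables restrict to that line.} They proved this for toric Fano varieties and for Grassmannians. The conjecture is a $p$-adic counterpart of the Gamma conjectures. Our main result, proved in Section \ref{sec:overconvergence}, is the following.

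\begin{theorem}\label{thm:flag}
For every flag variety $Y$ and every odd prime $p$, the entries of $\cF_Y$ are overconvergent. The same holds in torus-equivariant cohomology, for each coefficient of the Taylor expansion in the equivariant parameters.
\end{theorem}

\begin{example}
Let $Y$ be the full flag variety. By Kim's theorem \cite{Kim}, the restriction of the equivariant series $S^\pi(1)$ to a fixed point is $F(x,a)=\sum_\alpha K_\alpha(a)\pi^{2|\alpha|}x^\alpha$. Theorem \ref{thm:flag} gives an identity
\[ \prod_{\delta\in\Phi_+}\Gamma_p(\la a,\delta^\vee\ra)\cdot F(x^p,a/p)=\sum_{l=1}^{\#W}u_l(x,a)\,f_l(a+\theta)F(x,a),\]
where the $f_l$ are homogeneous polynomials giving a basis of the coinvariant algebra, and the Taylor coefficients in $a$ of the $u_l$ are overconvergent. For $n=1$ and $a=0$ this is the setting of \cite{Dw}.
\end{example}

In Section \ref{sec:ci} we pass to complete intersections. Let $L_1,\ldots,L_k$ be nef divisor classes on $Y$.

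\begin{theorem}\label{thm:fano}
Suppose that $L_1,\ldots,L_k$ and $c_1(Y)-\sum L_j$ are ample. Let $V\subset Y$ be a smooth complete intersection of divisors in the classes $L_j$, with $\dim V\ge3$. Then the entries of $\cF_V$ are overconvergent for every odd prime $p$.
\end{theorem}

This covers, for instance, Mukai's prime Fano threefolds of genus $7$, $8$, $9$ and $10$.

In the Calabi--Yau case $\sum L_j=c_1(Y)$, one uses the series
\[ I=\sum_\beta\prod_{j=1}^k(L_j+1)_{L_j\cdot\beta}\;S_\beta(1)\,x^\beta,\qquad (c)_m=\frac{\Gamma(c+m)}{\Gamma(c)}.\]
We view its coefficients in $H_V=H^*(Y)/\operatorname{Ann}(L_1\cdots L_k)$, and we put $\Gamma_p(V)=\Gamma_p(Y)/\prod\Gamma_p(L_j)$. Assume that $H_V$ is generated by the $D_i$. This holds for full flag varieties. It also holds when the general complete intersection $V$ is a connected threefold, by the Hodge index theorem. Choose homogeneous polynomials $f_l$ such that the $f_l(D)$ form a basis of $H_V$. The Wronskian matrix $\mathbf{W}\in\End(H_V)[\![x]\!]$ of the Picard--Fuchs system of $I$ is defined by $\mathbf{W}(f_l(D))=f_l(\theta+D)I$.

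\begin{theorem}\label{thm:cy}
There is a polynomial $\Delta\in\ZZ[x]$ with $\Delta(0)\neq0$ such that, for every odd prime $p\nmid\Delta(0)$, each entry of
$\mathbf{W}^{-1}\circ\Gamma_p(V)\circ\sigma\circ\mathbf{W}$
has the form $\sum_{d\ge0}P_d/\Delta^d$. Here $P_d$ is a polynomial of degree at most $Cd$ with coefficients of absolute value at most $C\kappa^d$, for some $C$ and some $\kappa<1$.
\end{theorem}

\begin{example}
We have $\log\Gamma_p(c)=\Gamma_p'(0)c-\frac13\zeta_p(3)c^3+\cdots$, so that $\Gamma_p(V)=1-\zeta_p(3)c_3(V)$ for a Calabi--Yau threefold. This is the limiting Frobenius matrix predicted from numerical experiments by Candelas, de la Ossa and van Straten \cite{COS}. Theorem \ref{thm:cy} applies to the complete intersections in type A flag varieties of \cite{BCKvS}, and to those in all other types.
\end{example}

\begin{example}
In the full flag variety, take two divisors of each class $D_i$. The degree zero component of $I$ is then $\sum\alpha!^2K_\alpha x^\alpha$, the generating series of Labelle's integers.
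\end{example}

Apart from \cite{Dw} and \cite{BPS}, the closest earlier results known to us are the following. Xu and Zhu \cite{XZ} constructed a Frobenius structure on the Frenkel--Gross connection. Together with the mirror theorem of Lam and Templier \cite{LT}, this gives a Frobenius structure for minuscule $Y$. In the Calabi--Yau case, the limiting matrix was computed for the quintic by Shapiro \cite{Sha}, for hypergeometric equations by Kedlaya \cite{Ked}, and for certain toric families by Beukers and Vlasenko \cite{BV}.

Our proof applies Dwork's method to Rietsch's mirror of $Y$, and it relies on the mirror theorem of Chow (Section \ref{sec:mirror}). There are two further ingredients. The first is a toric chart on the mirror for each torus fixed point of $Y$, in which the superpotential is the sum of the coordinates up to terms vanishing at $x=0$ (Section \ref{sec:charts}). These charts express all solutions of the quantum connection through $p$-adic Gamma integrals (Section \ref{sec:periods}). The second is the observation that a form of degree $d$ on the mirror has a cohomology class of degree $O(d)$ in $x$. Estimates on the open unit polydisc, where the solutions converge, then extend slightly beyond it (Section \ref{sec:overconvergence}). In this way we need no finiteness theorem for $p$-adic cohomology and no nondegeneracy of the superpotential.

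\section{Mirror interpretation}\label{sec:mirror}

Let $G$ be the adjoint Chevalley group over $\ZZ$ with Lie algebra $\gf$. It has a maximal torus $T$, Borel subgroups $B_\pm=TU_\pm$, and simple root subgroups $u_{\pm i}:\GG_a\to U_\pm$. The elements $\bar s_i=u_i(-1)u_{-i}(1)u_i(-1)$ define a lift $\bar w$ of each $w\in W$. Let $\chi:U_+\to\GG_a$ be the homomorphism given by the sum of the simple root coordinates.

Let $U_P^\pm$ be the unipotent subgroups with roots $\pm\Phi_P$. Let $Z\subseteq T$ be the torus on which $\alpha_i=1$ for all $i>\ell$. Its coordinates are $x_i=\alpha_i|_Z$ for $i\le\ell$. Put
\[ W^P=\{w\in W: w^{-1}\delta>0\text{ for all }\delta\in\Phi_+\setminus\Phi_P\},\]
and let $w_P$ be its longest element. Then $\{\delta\in\Phi_+:w_P^{-1}\delta<0\}=\Phi_P$.

We use Rietsch's mirror \cite{Rie} in the form of the geometric crystal of Berenstein and Kazhdan \cite{BK, LT}:
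\[ \cX=B_-\cap U_+Z\bar w_PU_+.\]
For $b=uz\bar w_Pu'\in\cX$, the element $z$ defines a map $\cX\to Z$, and the \emph{superpotential} is $\cW(b)=\chi(u)+\chi(u')$. The projection $B_-\to T$ restricts to a map $\gamma:\cX\to T$.

Each element of $U_+Z\bar w_PU_+$ can be written uniquely as $uyz\bar w_P$ with $u\in U_+$ and $y\in U_P^-$. Given $(y,z)$, there is a $u$ for which this product lies in $B_-$ exactly when $y\bar w_P\in U_+B_-$, and $u$ is then unique. The big cell $U_+B_-$ is a principal open subscheme of $G$. Hence the coordinate ring of $\cX$ is
\[ \cA=\ZZ[x_1^{\pm1},\ldots,x_\ell^{\pm1},y_1,\ldots,y_N,g^{-1}]\]
for some $g\in\ZZ[y]$, and $\cW$ and $\gamma$ are defined over $\ZZ$.

Conjugation by $\rho^\vee=\sum\omega_i^\vee$ is a $\GG_m$-action on $\cX$. In the resulting grading, $\cW$ has degree $1$, $\gamma$ has degree $0$ and $x^\beta$ has degree $c_1(Y)\cdot\beta$. In particular $\deg x_i\ge2$.

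All differential forms will be relative to $Z$. The space $\Omega^N$ of regular top forms on $\cX_\QQ$ contains a distinguished volume form $\omega$ of degree $0$. In suitable birational coordinates $t_1,\ldots,t_N$ on the fibers, it equals $\bigwedge dt_k/t_k$ \cite{Rie, LT}.

Let $H=H^*_{T^\vee}(Y;\QQ)$. This is a free module over the ring $\QQ[a]$ of polynomial functions of $a\in\hf^*$, and we fix a homogeneous basis. The fixed points of $Y$ are indexed by $W^P$. At the point $w$, the class $D_i$ restricts to $\la wa,\omega_i^\vee\ra$, and the Chern roots of $TY$ restrict to $\la wa,\delta^\vee\ra$ for $\delta\in\Phi_P$. We denote this restriction by $v\mapsto v|_w$.

\begin{theorem}[Chow \cite{Chow}]\label{thm:chow}
There is an isomorphism of graded $\QQ[\hbar,a,x^{\pm1}]$-modules
\[ \Omega^N[\hbar,a]\big/\big(\hbar d+d\cW+\la a,d\log\gamma\ra\big)\Omega^{N-1}[\hbar,a]\;\cong\;H[\hbar,x^{\pm1}]\]
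which sends $\omega$ to $1$ and the Gauss--Manin connection to the operators $\hbar\theta_i+D_i\star$. Here $\deg\hbar=\deg a=1$, and $H^{2j}$ has degree $j$.
\end{theorem}

In \cite{Chow} the coefficients are complex, and the sign of $a$ is a matter of convention. The equivariant classes $D_i$ separate the fixed points, so $1$ is a cyclic vector of the connection over the field of rational functions in $\hbar,a,x$. The isomorphism is therefore unique, and so it is defined over $\QQ$ and respects the gradings.

We set $\hbar=1$ and pull back by the action of $\pi\in\GG_m(\KK)$. Write
\[ \dd=d+\pi\,d\cW+\la a,d\log\gamma\ra.\]
We obtain a surjective $\KK[a,x^{\pm1}]$-linear map
\[ \Omega^N[a]\otimes\KK\to H\otimes\KK[x^{\pm1}],\qquad\xi\mapsto[\xi],\]
with the following properties.
\begin{enumerate}
\item[(M1)] Its kernel is the image of $\dd$, and $[\omega]=1$.
\item[(M2)] It sends the Gauss--Manin connection of $\dd$ to the rescaled quantum connection, whose fundamental solution is $S^\pi$.
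\item[(M3)] If $\xi$ is homogeneous of degree $d$, then $[\xi]$ involves only monomials $x^\beta$ with $c_1(Y)\cdot\beta\le d$.
\end{enumerate}
Until the end of Section \ref{sec:overconvergence}, the symbols $S$, $\Gamma_p(Y)$ and $\sigma$ refer to equivariant cohomology completed at $a=0$. Thus $\sigma$ acts on scalars by $(x,a)\mapsto(x^p,a/p)$.

\section{Toric charts}\label{sec:charts}

Let $\TT=\GG_m^N$ have coordinates $t_\delta$ indexed by $\delta\in\Phi_P$. Let $\cB=\ZZ[t^{\pm1},x^{\pm1}]$ be the coordinate ring of $\TT\times Z$. The charts below come from the multiplication of Bruhat cells, as in \cite{BK}. They are modeled on the Kazhdan--Lusztig product decomposition of a flag variety near a fixed point \cite{KL}.

\begin{proposition}\label{prop:charts}
For each $w\in W^P$ there is a morphism $j_w:\TT\times Z\to\cX$ over $Z$, defined over $\ZZ$, such that:
\begin{enumerate}
\item $j_w^*\cW=\sum_\delta t_\delta+R_w$, where $R_w$ lies in the ideal $(x_1,\ldots,x_\ell)$ of $\ZZ[t^{\pm1},x]$;
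\item $\gamma\circ j_w=w^{-1}\big(z\prod_\delta\delta^\vee(t_\delta)^{-1}\big)$;
\item $j_w^*\omega$ is a nonzero rational multiple of $\bigwedge_\delta dt_\delta/t_\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
A calculation in $SL_2$ gives $u_i(-t)\in U_-\bar s_i\,\alpha_i^\vee(t)^{-1}U_-$ over $\ZZ[t^{\pm1}]$. Let $v=s_{i_1}\cdots s_{i_l}$ be a reduced word. Multiplying these relations, we get
\begin{equation}\label{eq:lusztig}
u_v(t):=u_{i_1}(-t_1)\cdots u_{i_l}(-t_l)\in U_-\,\bar v\,\tau_v(t)^{-1}\,U_-,
\end{equation}
where $\tau_v(t)=\prod_k(s_{i_l}\cdots s_{i_{k+1}}\alpha_{i_k})^\vee(t_k)$. The roots in this product are the positive roots that $v$ makes negative.

Put $w'=w^{-1}w_P$. The positive roots made negative by $w^{-1}$ lie in $\Phi_P$. Hence the lengths of $w$ and $w'$ add up to $N$, and $\bar w\bar w'=\bar w_P$. Choose reduced words for $w$ and $w'$, with parameters $t$ and $t'$. By \eqref{eq:lusztig} we can write
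\[ u_w(t)=n\,\bar w\,b_1^{-1},\qquad u_{w'}(t')=b_2^{-1}\,\bar w'\,n',\]
where $n\in U_-\cap wU_+w^{-1}$, $n'\in U_-\cap w'^{-1}U_+w'$ and $b_1,b_2\in B_-$. The torus components of $b_1$ and $b_2$ are $\tau_w(t)$ and $w'(\tau_{w'}(t'))$. Define
\[ j_w(t,t',z)=b_1\cdot\bar w^{-1}z\bar w\cdot b_2=u_w(t)^{-1}\cdot n\,z\,m\cdot\bar w_P\,u_{w'}(t')^{-1},\qquad m=\bar w_Pn'\bar w_P^{-1}.\]
The first expression shows that this element lies in $B_-$.

Since $w\in W^P$, we have $n\in U_P^-$ and $m\in U_P^+\cap wU_+w^{-1}$. In the unipotent group $wU_+w^{-1}$ we factor
\[ n\cdot zmz^{-1}=g_+g_-,\qquad g_\pm\in U_\pm\cap wU_+w^{-1}.\]
The factors are unique, and their coordinates are integer polynomials in those of the product. We have $g_-\in U_P^-$ and $\bar w_P^{-1}U_P^-\bar w_P\subseteq U_+$. Hence
\[ j_w(t,t',z)=u_w(t)^{-1}g_+\cdot z\bar w_P\cdot(\bar w_P^{-1}z^{-1}g_-z\bar w_P)\,u_{w'}(t')^{-1}\]
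is a point of $\cX$ over $z$, and
\[ j_w^*\cW=\sum t_k+\sum t'_k+\chi(g_+)+\chi(\bar w_P^{-1}z^{-1}g_-z\bar w_P).\]
The coordinates of $zmz^{-1}$ and of $z^{-1}nz$ are polynomial in $x$ and vanish at $x=0$. The factorization above therefore shows that $g_+$ is polynomial in $x$ and equals $1$ at $x=0$. Its conjugate
\[ z^{-1}nz\cdot m=(z^{-1}g_+z)(z^{-1}g_-z)\]
shows the same for $z^{-1}g_-z$. This proves (1).

The torus component of $j_w(t,t',z)$ is $w^{-1}\big(z\cdot w(\tau_w(t))\cdot w_P(\tau_{w'}(t'))\big)$. The roots that occur in $w(\tau_w(t))$ are the $-\delta$ with $\delta\in\Phi_P$ and $w^{-1}\delta<0$. Those that occur in $w_P(\tau_{w'}(t'))$ are the $-\delta$ with $\delta\in\Phi_P$ and $w^{-1}\delta>0$. Labeling the parameters $(t,t')$ by these roots $\delta$ gives (2).

For (3), we first check that $j_w$ is injective on complex points. We have $b_1\in U_+\bar wU_+$ and $b_2\in U_+\bar w'U_+$, and the lengths add. So the point $j_w(t,t',z)$ determines the flag $b_1B_+$. This flag determines $b_1\in B_-\cap U_+\bar wU_+$, and hence $b_2$. The Gauss decompositions of $b_1\bar w^{-1}$ and $\bar w'^{-1}b_2$ then determine $u_w(t)$ and $u_{w'}(t')$, which determine $t$ and $t'$. By dimension, $j_w$ is dominant.

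Now write $j_w^*\omega=f\bigwedge dt_\delta/t_\delta$, where $f$ is a nonzero Laurent polynomial in $t$ and $x$. The absolute form $j_w^*\omega\wedge\bigwedge dx_i/x_i$ is a wedge product of logarithmic differentials of rational functions. It thus has at most a simple pole along every boundary divisor of every smooth toric compactification of $\TT\times Z$. So $f$ has no pole along these divisors, and $f$ is constant.
\end{proof}

\begin{example}
For $Y=\PP^2$ and $w=1$, we find $j_w^*\cW=t_1+t_2+x/(t_1t_2)$, and $\gamma$ is the class of $\operatorname{diag}(x/(t_1t_2),t_1,t_2)$ in $PGL_3$.
\end{example}

\section{Periods}\label{sec:periods}

We begin in dimension one. Dwork's splitting function is
\[ E(t)=\exp\big(\pi(t-t^p)\big)=\sum_{m\ge0} E_mt^m.\]
Its coefficients satisfy $|E_m|\le p^{-m(p-1)/p^2}$, and $E(t)^{-1}=E(-t)$. Define a linear map $\cG_c:\KK[t^{\pm1}]\to\KK[\![c]\!]$ by
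\[ \cG_c(t^m)=(-\pi)^{-m}(c)_m\qquad(m\in\ZZ).\]
It plays the role of the normalized integral against $t^ce^{\pi t}dt/t$. The next lemma is essentially due to Dwork and Boyarsky \cite{Boy}. We prove it in order to fix the normalization.

\begin{lemma}\label{lem:gamma}
\begin{enumerate}
\item The coefficient of $c^j$ in $\cG_c(t^m)$ has absolute value at most $p^2(1+\|m\|)^j$. So $\cG_c$ extends to Laurent series that converge near $|t|=1$.
\item $\cG_c$ vanishes on the image of $t\partial_t+\pi t+c$.
\item $\cG_c\big(E(t)^{-1}t^{pm}\big)=\Gamma_p(-c)\,\cG_{c/p}(t^m)$ for all $m\in\ZZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\ge1$ we have
\[ (c)_m=c\,(m-1)!\prod_{i<m}(1+c/i),\qquad (c)_{-m}=\frac{(-1)^m}{m!}\prod_{i\le m}(1-c/i)^{-1}.\]
Legendre's formula gives $|\pi^m/m!|\le1$ and $|(m-1)!/\pi^m|\le p^2m$. Together with $|1/i|\le i$, this proves (1). Part (2) is the relation $(c)_{m+1}=(c+m)(c)_m$.

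Let $h_m$ be the left-hand side of (3). Applying (2) to $E(t)^{-1}t^{pm}$ gives $(m+c/p)h_m+\pi h_{m+1}=0$. Therefore $h_m=h_0\,\cG_{c/p}(t^m)$, and it remains to compute $h_0$.

On the disc $|c|\le1/p$, the first product formula bounds $|\cG_c(t^m)|$ by $p^2m\,p^{m/(p(p-1))}$. Since $1/(p(p-1))<(p-1)/p^2$, the series defining $h_0$ converges uniformly on this disc. For $i\in\NN$, its value at $c=-pi$ is
\[ \frac{(pi)!}{\pi^{pi}}\,[t^{pi}]\big(E(t)^{-1}e^{\pi t}\big)=\frac{(pi)!}{\pi^{pi}}\cdot\frac{\pi^i}{i!}=\frac{(pi)!}{(-p)^i\,i!}=\Gamma_p(pi).\]
Hence $h_0=\Gamma_p(-c)$.
\end{proof}

We now introduce the rings in which we work. Let $\cO$ be the ring of integers of $\KK$. For a ring $A$ with a finite set of generators, let $A_{\le d}$ be the $\cO$-span in $A\otimes\cO$ of the monomials of degree at most $d$ in these generators. For $\cA$ and $\cB$ we use the generators displayed earlier. Let $A^\dagger$ be the weak completion tensored with $\KK$. It consists of the sums
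\[ \sum_d c_df_d,\qquad f_d\in A_{\le d},\quad c_d\in\KK,\quad |c_d|\le C\kappa^d\ \text{ for some }\kappa<1.\]
A power series with radius of convergence greater than $1$ can be evaluated at any integral element of $A^\dagger$, and the result lies in $A^\dagger$ \cite{MW}. So for integral $f$, the elements $E(f)$, $\exp(\pi pf)$, $\log(1+pf)$ and $(1+pf)^{-1}$ all lie in $A^\dagger$.

For $0<r<1$, let $\cR_r$ be the completion of $\KK[x^{\pm1}]$ for the Gauss norm
\[ \Big|\sum c_\beta x^\beta\Big|_r=\max_\beta|c_\beta|\,r^{\beta_1+\cdots+\beta_\ell}.\]
Statements about power series in $a$ are understood coefficient by coefficient. The radius $r$ will be close enough to $1$ for the finitely many coefficients under consideration.

Fix $w\in W^P$, and put
\[ \cG^w(t^\nu x^\beta)=x^\beta\prod_{\delta\in\Phi_P}\cG_{-\la wa,\delta^\vee\ra}(t^{\nu_\delta}).\]
Consider the Banach algebra of Laurent series that converge for $|x_i|=r$ and $\varrho^{-1}\le|t_\delta|\le\varrho$, where $\varrho>1$. By Lemma \ref{lem:gamma}(1), $\cG^w$ extends to a continuous map from this algebra to $\cR_r[\![a]\!]$. If $\varrho$ is close to $1$, all monomials of $R_w$ have norm less than $1$, so the algebra contains $e^{\pi R_w}$. It also contains any given element of $\cB^\dagger$ once $r$ and $\varrho$ are close to $1$.

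\begin{definition}
For $f\in\cB^\dagger[\![a]\!]$, the \emph{period} of the form $f\cdot j_w^*\omega$ is
\[ \cP_w(f\cdot j_w^*\omega)=\cG^w\big(fe^{\pi R_w}\big).\]
For a top form $\xi$ with coefficients in $\cA^\dagger[\![a]\!]$, we put $\cP_w(\xi)=\cP_w(j_w^*\xi)$.
\end{definition}

By Proposition \ref{prop:charts}, in the chart $j_w$ we have
\[ e^{\pi R_w}\circ\dd=\Big(d+\sum_\delta\big(\pi t_\delta-\la wa,\delta^\vee\ra\big)\frac{dt_\delta}{t_\delta}\Big)\circ e^{\pi R_w}.\]
So Lemma \ref{lem:gamma}(2) shows that $\cP_w$ vanishes on $\dd$-exact forms with coefficients in $\cB^\dagger[\![a]\!]$.

\begin{proposition}\label{prop:periods}
For every $\xi\in\Omega^N[a]\otimes\KK$, we have $\cP_w(\xi)=(S^\pi[\xi])|_w$. Moreover, the entries of $S^\pi$ and of its inverse lie in $\cR_r[\![a]\!]$ for every $r<1$.
\end{proposition}

\begin{proof}
By (M1), $\cP_w(\xi)$ depends only on $[\xi]$. It is a Laurent series in $x$ whose exponents are bounded below. Put $\lambda_i=\la wa,\omega_i^\vee\ra$. In the chart, the Gauss--Manin connection acts on the coefficient of $j_w^*\omega$ by $\theta_i+\pi\theta_i(R_w)+\lambda_i$. Hence $\cP_w$ intertwines this connection with $\theta_i+\lambda_i$.

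Write $\cP_w\circ(S^\pi)^{-1}=\sum_\beta x^\beta\phi_\beta$, where the $\phi_\beta$ are $\KK[\![a]\!]$-linear functionals on the completion of $H\otimes\KK$. By (M2) and \eqref{eq:S},
\[ \phi_\beta\circ(D_i-\lambda_i-\beta_i)=0\quad\text{for all }i.\]
The operator $D_i-\lambda_i$ is topologically nilpotent, so $\phi_\beta=0$ for $\beta\neq0$. The $D_i$ separate the fixed points, so the localization theorem shows that $\phi_0$ is a multiple of restriction to $w$. The multiple is $1$, because $[\omega]=1$ and $\cP_w(\omega)=1+O(x)$. This proves the formula.

The period of an algebraic form lies in $\cR_r[\![a]\!]$ for every $r<1$. In each degree, restriction to the fixed points is an injective map of finite-dimensional vector spaces. Since $\xi\mapsto[\xi]$ is surjective, the entries of $S^\pi$ lie in $\cR_r[\![a]\!]$.

Finally, the trace of $D_i\star$ is homogeneous of degree $1$ in $a$ and $x$. It does not involve $x$, because $\deg x_j\ge2$. Then \eqref{eq:S} gives $\theta_i\log\det S=0$. So $\det S=1$, and $(S^\pi)^{-1}$ is the adjugate of $S^\pi$.
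\end{proof}

\section{Overconvergence}\label{sec:overconvergence}

The key step is to bound the cohomology class of a form in terms of its degree. Write $dy=dy_1\wedge\cdots\wedge dy_N$.

\begin{proposition}\label{prop:estimate}
There are constants $C_0$ and $C_{\mu,\e}$ with the following property. Let $d\ge1$ and $f\in\cA_{\le d}$, and let $\sum c_{\mu,\beta}\,a^\mu x^\beta$ be any coordinate of $[f\,dy]$. Then:
\begin{enumerate}
\item $c_{\mu,\beta}=0$ unless $\|\beta\|\le C_0d$;
\item $|c_{\mu,\beta}|\le C_{\mu,\e}\,p^{\e d}$ for every $\e>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, $C$ denotes constants that are independent of $d$, $f$, $\mu$ and $r$. The ratio $j_w^*(f\,dy)/j_w^*\omega$ is a Laurent polynomial in $t$ and $x$. Its coefficients are bounded by $C$, and its exponents have size at most $Cd$.

Since $R_w$ is polynomial in $x$, the exponents of $x$ in $\cP_w(f\,dy)$ satisfy $\beta_i\ge-Cd$. This holds for all $w$, and $(S^\pi)^{-1}$ is a power series. By Proposition \ref{prop:periods}, the same lower bound therefore holds for $[f\,dy]$. On the other hand, (M3) gives $c_1(Y)\cdot\beta\le Cd$. As $c_1(Y)$ is ample, these bounds imply (1).

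The term $\pi^mR_w^m/m!$ of $e^{\pi R_w}$ has coefficients in $\cO$. It lies in $(x)^m$, and its exponents in $t$ have size at most $Cm$. By Lemma \ref{lem:gamma}(1), the coefficient of $a^\mu$ in $\cP_w(f\,dy)$ has $r$-norm at most a constant, depending on $\mu$, times
\[ r^{-Cd}\sup_{m\ge0}r^m(d+m)^{\|\mu\|}.\]
We recover $[f\,dy]$ from its periods by inverting the restriction to the fixed points, degree by degree, and then applying $(S^\pi)^{-1}$. Each coefficient of the result involves only finitely many coefficients of the periods. Hence
\[ \Big|\sum_\beta c_{\mu,\beta}x^\beta\Big|_r\le C_{\mu,r}\,d^{\|\mu\|+N}\,r^{-Cd}\]
for some constant $C_{\mu,r}$. By (1), this gives $|c_{\mu,\beta}|\le C_{\mu,r}\,d^{\|\mu\|+N}r^{-(C+C_0)d}$. We obtain (2) by choosing $r$ close enough to $1$.
\end{proof}

\begin{corollary}\label{cor:extension}
For every $\xi\in\cA^\dagger[\![a]\!]\,dy$ there is a class $v$, with coordinates in $\ZZ[x^{\pm1}]^\dagger[\![a]\!]$, such that $\cP_w(\xi)=(S^\pi v)|_w$ for all $w\in W^P$.
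\end{corollary}

\begin{proof}
By linearity in $a$, we may assume that $\xi=\sum c_df_d\,dy$ with $f_d\in\cA_{\le d}$ and $|c_d|\le C\kappa^d$. Put $v=\sum c_d[f_d\,dy]$. Apply Proposition \ref{prop:estimate} with $p^\e\kappa<1$. It shows that this sum converges, and that the coefficient of $a^\mu x^\beta$ is at most a constant, depending on $\mu$, times $(p^\e\kappa)^{\|\beta\|/C_0}$. The identity follows from Proposition \ref{prop:periods} by continuity in $\cR_r[\![a]\!]$.
\end{proof}

We turn to the action of Frobenius. Let $A$ be one of the rings $\cA$, $\cB$ or $\cB[\tau]$. In the last two cases we regard $A$ as an $\cA$-algebra through $j_w$. Let $\psi:\cA\to A^\dagger$ be a homomorphism with integral values, such that $\psi(x_i)=x_i^p$ and $\psi(f)\equiv f^p\pmod p$ for all $f\in\cA$. Put
\[ \mathcal{E}_\psi=E(\cW)^{-1}\exp\big(\pi(\psi\cW-\cW^p)\big)\exp\Big(\frac1p\big\la a,\log(\psi\gamma/\gamma^p)\big\ra\Big)\in A^\dagger[\![a]\!].\]
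For a form $\xi=\xi(a)$ on $\cX$, define
\[ \psi^\sharp\xi=\mathcal{E}_\psi\cdot\psi^*\xi(a/p).\]
Taking the logarithmic derivative of $\mathcal{E}_\psi$ shows that $\psi^\sharp$ commutes with $\dd$.

Let $\varphi:\cA\to\cA^\dagger$ be given by $x_i\mapsto x_i^p$ and $y_k\mapsto y_k^p$. This is well defined, since $g(y^p)\equiv g(y)^p\pmod p$.

\begin{proposition}\label{prop:frobenius}
For all $\xi\in\Omega^N[a]\otimes\KK$ and all $w\in W^P$,
\[ \cP_w(\varphi^\sharp\xi)=p^N\,\Gamma_p(Y)|_w\cdot\sigma\big(\cP_w(\xi)\big).\]
\end{proposition}

\begin{proof}
We compare $\varphi$ with the Frobenius lift $\varphi_\TT:(t,x)\mapsto(t^p,x^p)$ of the chart, by the homotopy argument of \cite{MW}. Define $\psi:\cA\to\cB[\tau]^\dagger$ by $x_i\mapsto x_i^p$ and
\[ y_k\mapsto(1-\tau)\,\varphi_\TT(j_w^*y_k)+\tau\,(j_w^*y_k)^p.\]
The image of $g$ is congruent to the unit $(j_w^*g)^p$ modulo $p$, so $\psi$ is well defined. Its specializations at $\tau=0$ and $\tau=1$ are $\psi_0=\varphi_\TT\circ j_w^*$ and $\psi_1=j_w^*\circ\varphi$.

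Write $\psi^\sharp\xi=\xi_\tau+d\tau\wedge\zeta_\tau$. The form $\xi$ has top degree, so it is $\dd$-closed, and hence so is $\psi^\sharp\xi$. This gives $\partial_\tau\xi_\tau=\dd\zeta_\tau$. Integration from $0$ to $1$ preserves overconvergence, because $|1/m|\le m$. So $\psi_1^\sharp\xi-\psi_0^\sharp\xi$ is $\dd$-exact, and
\[ \cP_w(\varphi^\sharp\xi)=\cP_w(\psi_0^\sharp\xi).\]

By Proposition \ref{prop:charts}(2), we have $\psi_0\gamma=\gamma^p$. Write $j_w^*\cW=\sum n_MM$, where $M$ runs over monomials in $t$ and $x$, and $n_M\in\ZZ$. Then
\[ \mathcal{E}_{\psi_0}=\prod_ME(M)^{-n_M}.\]
Indeed, if the $M$ are treated as independent variables, both sides are overconvergent series with Taylor expansion $\exp\big(\pi\sum n_M(M^p-M)\big)$. The monomials of $R_w$ have norm less than $1$ in the Banach algebra of Section \ref{sec:periods}. In that algebra we therefore have
\[ \mathcal{E}_{\psi_0}\,e^{\pi R_w}=\prod_\delta E(t_\delta)^{-1}\cdot\varphi_\TT\big(e^{\pi R_w}\big).\]
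Let $j_w^*\xi=f\cdot j_w^*\omega$. By Proposition \ref{prop:charts}(3), $\varphi_\TT$ multiplies $j_w^*\omega$ by $p^N$. Hence
\[ \cP_w(\psi_0^\sharp\xi)=p^N\,\cG^w\Big(\prod_\delta E(t_\delta)^{-1}\cdot\big(fe^{\pi R_w}\big)(t^p,x^p,a/p)\Big).\]
Now apply Lemma \ref{lem:gamma}(3) in each variable $t_\delta$, with $c=-\la wa,\delta^\vee\ra$. We obtain $p^N\prod_\delta\Gamma_p(\la wa,\delta^\vee\ra)\cdot\sigma(\cP_w(\xi))$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
Let $v_0$ be a basis vector of $H$, and choose $\xi$ with $[\xi]=v_0$. Let $v$ be the class attached to $\varphi^\sharp\xi$ by Corollary \ref{cor:extension}. By Propositions \ref{prop:periods} and \ref{prop:frobenius},
\[ (S^\pi v)|_w=p^N\big(\Gamma_p(Y)\,\sigma(S^\pi v_0)\big)\big|_w\quad\text{for all }w\in W^P.\]
Restriction to the fixed points is injective, so $\cF_Y(v_0)=p^{-N}v$, with coordinates in $\cR_r[\![a]\!]$. The left-hand side is a power series in $x$, and the right-hand side is overconvergent. This proves the equivariant statement. The nonequivariant one is the case $a=0$.
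\end{proof}

\section{Complete intersections}\label{sec:ci}

From now on, $H=H^*(Y;\QQ)$ and $S$ are nonequivariant. We assume that the classes $L_j$ and $c_1(V):=c_1(Y)-\sum L_j$ are nef. We write $L\beta=(L_j\cdot\beta)_j\in\NN^k$, $e=\prod L_j$ and $\Gamma_p(V)=\Gamma_p(Y)\prod\Gamma_p(-L_j)$. The idea is to take one more Gamma integral for each $L_j$, and then to repeat the argument of Proposition \ref{prop:estimate}.

Introduce variables $s_1,\ldots,s_k$. Define a $\QQ[x]$-linear map $\la\,\cdot\,\ra:H[s,x]\to H[\![x]\!]$ by
\[ \la s^\nu v\ra=\sum_\beta\prod_j(L_j)_{\nu_j+L_j\cdot\beta}\;S_\beta(v)\,x^\beta\qquad(v\in H).\]
Let $\tS\in\End(H)[\![x]\!]$ be its restriction to $H$, so that $\tS(0)=1$. Let $\circledast$ be the quantum product with each $x^\beta$ replaced by $x^\beta s^{L\beta}$. Comparing coefficients in \eqref{eq:S} gives, for all $f\in H[s,x]$,
\begin{align}
(\theta_i+D_i)\la f\ra&=\la\theta_if+D_i\circledast f\ra,\label{eq:derivative}\\
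\la s_jf\ra&=\la s_j\partial_{s_j}f+L_j\circledast f\ra.\label{eq:parts}
\end{align}

\begin{lemma}\label{lem:reduction}
There is a polynomial $\Delta\in\ZZ[x]$ with $\Delta(0)\ne0$ such that, for all $v\in H$ and $\nu\in\NN^k$,
\[ \la s^\nu v\ra=\tS(Q/\Delta^l)\quad\text{for some $Q\in H[x]$ and $l\in\NN$, with }\ l,\ \deg Q\le C(1+\|\nu\|).\]
The polynomial $\Delta$ involves only variables $x_i$ of $c_1(V)$-degree zero. If $c_1(V)$ is ample, we can take $\Delta=1$, and the coefficient of $x^\beta$ in $Q$ has degree at most $\deg v+\|\nu\|-c_1(V)\cdot\beta$.
\end{lemma}

\begin{proof}
Grade $H[s,x]$ by $\deg s_j=1$, $\deg H^{2l}=l$ and $\deg x_i=0$. The term of $L_j\circledast$ that contains $x^\beta$ has degree $1-c_1(V)\cdot\beta$. Let $\Lambda_j$ be the sum of the terms of degree $1$. By \eqref{eq:parts},
\[ \la(s_j-\Lambda_j)f\ra=\la M_jf\ra,\qquad M_j=s_j\partial_{s_j}+L_j\circledast-\Lambda_j,\]
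and $M_j$ does not raise the degree.

At $x=0$, the operator $\Lambda_j$ is the cup product with $L_j$. So $H$ and the images of the operators $s_j-\Lambda_j$ span $H[s]$ at $x=0$. This remains true in degrees at most $N+1$ after inverting a suitable minor $\Delta$ with $\Delta(0)\neq0$. Thus, for each $j$ and each homogeneous basis vector $v$, we can fix a homogeneous identity
\[ \Delta\,s_jv=v'+\sum_i(s_i-\Lambda_i)f_i,\qquad v'\in H[x],\quad f_i\in H[s,x].\]
Multiplying by $s^\nu$, we get
\[ \Delta\,\la s^\nu s_jv\ra=\la s^\nu v'\ra+\sum_i\la M_i(s^\nu f_i)\ra.\]

Define the height of a monomial $s^\nu v$ to be $(N+1)\deg(s^\nu v)+N-\deg v$. Every monomial on the right has smaller height than $s^\nu s_jv$. Each such step introduces one factor $\Delta$ and raises the degree in $x$ by a bounded amount. Iterating gives the first claim.

The $\Lambda_j$, and hence $\Delta$, involve only variables of $c_1(V)$-degree zero. If there are none, we may take $\Delta=1$, $v'=L_jv$ and $f_i=\delta_{ij}v$. If we then give $x^\beta$ the degree $c_1(V)\cdot\beta$, no step raises the degree. This proves the last claim.
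\end{proof}

For the series $\tS$ and $\la f\ra$, and for those derived from them, the superscript $\pi$ denotes the substitution $x^\beta\mapsto\pi^{c_1(V)\cdot\beta}x^\beta$. This substitution fixes $\Delta$. For $S$, the superscript keeps its earlier meaning. When $p\nmid\Delta(0)$, we regard $\ZZ[x,\Delta^{-1}]^\dagger$ as a subring of $\KK[\![x]\!]$. It is stable under $x\mapsto x^p$, since $\Delta(x^p)\equiv\Delta^p\pmod p$.

\begin{proposition}\label{prop:twisted}
If $p$ is odd and $p\nmid\Delta(0)$, then the entries of
\[ \widetilde\cF=(\tS^\pi)^{-1}\circ\Gamma_p(V)\circ\sigma\circ\tS^\pi\]
lie in $\ZZ[x,\Delta^{-1}]^\dagger$.
\end{proposition}

\begin{proof}
Let $v$ be a basis vector of $H$. We first estimate
\[ \pi^{-\|\nu\|}\la s^\nu v\ra^\pi=\sum_\beta\prod_j\frac{(L_j)_{\nu_j+L_j\cdot\beta}}{\pi^{\nu_j+L_j\cdot\beta}}\cdot\pi^{c_1(Y)\cdot\beta}S_\beta(v)\,x^\beta.\]
The classes $L_j$ are nilpotent. By Lemma \ref{lem:gamma}(1) and Proposition \ref{prop:periods}, this series has $r$-norm at most $C_r(1+\|\nu\|)^N$ for every $r<1$.

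The Gauss norm is multiplicative, $|\Delta|_r\le1$, and $|\det\tS^\pi|_r\ge1$ because $\tS(0)=1$. Let $Q$ be as in Lemma \ref{lem:reduction}. By Cramer's rule, $\pi^{-\|\nu\|}Q^\pi$ satisfies a bound of the same form. Its degree is at most $C(1+\|\nu\|)$. Letting $r$ approach $1$, we conclude that
\begin{equation}\label{eq:Qbound}
\text{the coefficients of }\pi^{-\|\nu\|}Q^\pi\text{ are at most }C_\e\,p^{\e\|\nu\|},\quad\text{for every }\e>0.
\end{equation}

Write $\cF_Y=\sum\cF_\beta x^\beta$. We start from the identity $\Gamma_p(Y)\,\sigma(S^\pi v)=S^\pi\cF_Y(v)$. Replace each $x^\beta$ by $x^\beta s^{L\beta}$, and multiply by $\prod_jE(s_j)=\sum E_\nu s^\nu$. Then apply the linear map
\[ s^\nu\mapsto\prod_j\pi^{-\nu_j}(L_j)_{\nu_j}=\prod_j\cG_{L_j}\big((-t)^{\nu_j}\big).\]
On the left-hand side we use Lemma \ref{lem:gamma}(3) with $t=-s_j$ and $c=L_j$, noting that $E(s_j)=E(t)^{-1}$. The result is
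\[ \Gamma_p(V)\,\sigma(\tS^\pi v)=\sum_{\nu,\beta}E_\nu\,x^\beta\,\pi^{-\|\nu+L\beta\|}\big\la s^{\nu+L\beta}\cF_\beta(v)\big\ra^\pi.\]
For each power of $x$, only finitely many $\beta$ contribute and the sum over $\nu$ converges.

Now apply $(\tS^\pi)^{-1}$. By Lemma \ref{lem:reduction}, the term indexed by $(\nu,\beta)$ becomes a polynomial divided by a power of $\Delta$. The degree of the polynomial and the exponent of $\Delta$ are $O(1+\|\nu\|+\|\beta\|)$. The coefficients $E_\nu$ decay geometrically, and so do the $\cF_\beta$ by Theorem \ref{thm:flag}. By \eqref{eq:Qbound} with $\e$ small, the sum converges in $\ZZ[x,\Delta^{-1}]^\dagger$.
\end{proof}

Multiplication by $e$ embeds $H_V=H/\operatorname{Ann}(e)$ into $H$. The following lemma transfers Proposition \ref{prop:twisted} to $H_V$.

\begin{lemma}\label{lem:descent}
Let $\mathbf{W}\in\End(H_V)[\![x]\!]$ satisfy $\mathbf{W}(0)=1$ and $e\mathbf{W}=\tS\mathbf{C}$, where $\mathbf{C}$ is a matrix over $\QQ[x,\Delta^{-1}]$ that has a left inverse over this ring. For $p$ as in Proposition \ref{prop:twisted}, the entries of $(\mathbf{W}^\pi)^{-1}\circ\Gamma_p(V)\circ\sigma\circ\mathbf{W}^\pi$ lie in $\ZZ[x,\Delta^{-1}]^\dagger$.
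\end{lemma}

\begin{proof}
Since $e\circ\sigma=p^k\,\sigma\circ e$, we have
\[ \mathbf{C}^\pi\circ(\mathbf{W}^\pi)^{-1}\circ\Gamma_p(V)\circ\sigma\circ\mathbf{W}^\pi=p^k\,\widetilde\cF\circ\mathbf{C}^\pi.\]
The matrix of the right-hand side is $p^k\widetilde\cF(x)\,\mathbf{C}^\pi(x^p)$, whose entries lie in $\ZZ[x,\Delta^{-1}]^\dagger$. Now multiply by the left inverse of $\mathbf{C}^\pi$.
\end{proof}

For $v\in H$, put
\[ \mathbf{I}(v)=\sum_\beta\prod_j(L_j+1)_{L_j\cdot\beta}\,S_\beta(v)\,x^\beta.\]
Then $e\,\mathbf{I}(v)=\la s_1\cdots s_k\,v\ra$, and $I$ is the image of $\mathbf{I}(1)$ in $H_V[\![x]\!]$.

\begin{proof}[Proof of Theorem \ref{thm:cy}]
Here $c_1(V)=0$, so $\mathbf{W}^\pi=\mathbf{W}$. Clearly $\mathbf{W}(0)=1$. By \eqref{eq:derivative}, each series $e\,f_l(\theta+D)I$ has the form $\la f\ra$. So Lemma \ref{lem:reduction} gives $e\mathbf{W}=\tS\mathbf{C}$, with $\mathbf{C}$ defined over $\QQ[x,\Delta^{-1}]$. The map $\mathbf{C}(0)=e$ is injective, so some maximal minor of $\mathbf{C}$ is nonzero at $x=0$. Multiply $\Delta$ by the numerator of this minor. Then $\mathbf{C}$ has a left inverse, and Lemma \ref{lem:descent} applies.
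\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fano}]
Here $\Delta=1$. Let $d=\dim V$. By the Lefschetz theorems, $H^2(V)=H^2(Y)$, the image of $H$ in $H^*(V)$ is $H_V$, and there is an orthogonal decomposition $H^*(V)=H_V\oplus H^d_{\mathrm{van}}$. The monodromy of the family of such $V$ fixes $H_V$. Its action on the vanishing cohomology $H^d_{\mathrm{van}}$, if this is nonzero, is absolutely irreducible and nontrivial \cite[\S5]{Del}. The operators $D_i\star$ commute with the monodromy. So they preserve both summands, and they act on $H^d_{\mathrm{van}}$ by scalars. Let $S_V$ be the fundamental solution for $V$, and let $\Sigma$ be the set of indices $i$ for which $x_i$ has $c_1(V)$-degree $1$.

By the grading and the divisor axiom, $D_i\star$ acts on $H^d_{\mathrm{van}}$ as $n_ix_i$, with $n_i=0$ for $i\notin\Sigma$. The $n_i$ are integers, since the quantum product of a Fano manifold is defined over $\ZZ$ \cite{MS}. Classes of positive degree in $H_V$ annihilate $H^d_{\mathrm{van}}$. On this summand we thus have $S_V=\exp(\sum n_ix_i)$ and
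\[ \cF_V=p^{-d/2}\prod_{i\in\Sigma}E(x_i)^{-n_i},\]
which is overconvergent.

On $H_V$ we use the quantum Lefschetz theorem \cite{CG, KKP}. Restore the loop parameter $\hbar$. The theorem says that the restriction of $\mathbf{I}(v)$ to $V$ equals the fundamental solution of $V$, at the point given by the mirror map, applied to a vector in $H_V[\hbar][\![x]\!]$. By homogeneity, the mirror map is $\sum_{i\in\Sigma}m_ix_i$ times the unit class. Setting $\hbar=1$, we get
\[ \mathbf{I}(v)|_V=\exp\Big(\sum_{i\in\Sigma}m_ix_i\Big)S_V\big(\mathbf{B}(v)\big).\]
Here $\mathbf{B}:H\to H_V[x]$ has the restriction map as its constant term, and its other terms strictly lower the cohomological degree.

The number $m_i$ is the degree zero component of the coefficient of $x_i$ in $\mathbf{I}(1)$. It equals $\prod_j(L_j\cdot\beta)!$ times a one-point descendant invariant of $Y$ in the class $\beta$ of a line. The moduli space of pointed lines in $Y$ is a smooth projective variety, so $m_i\in\ZZ$.

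Restrict $\mathbf{I}$ and $\mathbf{B}$ along a graded section of $H\to H_V$. Then $\mathbf{B}$ is unipotent, so it has a polynomial inverse. Lemma \ref{lem:reduction} gives $e\,\mathbf{I}=\tS\mathbf{C}_0$ with $\mathbf{C}_0$ polynomial. The constant term of $\mathbf{C}_0$ is $e$, and its other terms raise the degree by less than $k$. Composing $\mathbf{C}_0$ with a graded left inverse of $e$ gives a unipotent matrix, so $\mathbf{C}_0$ has a polynomial left inverse.

We can therefore apply Lemma \ref{lem:descent} with $\mathbf{W}=\exp(\sum m_ix_i)\,S_V|_{H_V}$ and $\mathbf{C}=\mathbf{C}_0\mathbf{B}^{-1}$. It shows that $\prod E(x_i)^{-m_i}\cdot\cF_V|_{H_V}$ is overconvergent. Multiplying by $\prod E(x_i)^{m_i}$ completes the proof.
\end{proof}

\section{Conclusion and open problems}

The conjecture of \cite{BPS} remains open for general Fano varieties. Our proof uses a graded mirror theorem, together with one chart as in Proposition \ref{prop:charts} for each fixed point. It is natural to look for such charts on the mirrors of other Fano varieties with a torus action.

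Theorem \ref{thm:flag} comes from the action of Frobenius on the top twisted de Rham cohomology of $\cX$. We have not shown that the overconvergent twisted cohomology vanishes in lower degrees. If it does, then the trace formula expresses the exponential sums of $\cW$ over finite fields through Gromov--Witten invariants and $\Gamma_p$, in the manner of the Gross--Koblitz formula. Similarly, we have not compared the Frobenius structure of Theorem \ref{thm:cy} with the crystalline cohomology of a mirror family, and that theorem says nothing about the primes dividing $\Delta(0)$.

The estimates of Section \ref{sec:overconvergence} give overconvergence, but they do not bound the denominators of $\cF_Y$ explicitly. An integral refinement should determine the slopes of Frobenius, and it should lead to congruences for the integers $\alpha!^2K_\alpha$ that generalize those of the Ap\'ery numbers. Finally, one may ask whether $\cF_Y$ can be recovered from the behavior near roots of unity of the $q$-analogs studied in \cite{Lab}.

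\end{document}
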